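\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[The endpoint of the nonelliptic Carleson problem]{The endpoint of Carleson's problem for the nonelliptic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the nonelliptic Schr\"odinger equation with data in $H^{1/2}(\R^n)$ converge almost everywhere to their data. The exponent is optimal, and this settles the endpoint that Rogers, Vargas and Vega left open for $n\ge3$. No curvature is used: the result is true for every real symbol of principal type and of order greater than one, and it holds outside a set of zero $\alpha$-dimensional Hausdorff measure for data in $H^{(n+1-\alpha)/2}$. The main estimate says that the set of points at which $N$ dyadic pieces of the solution are large at a common time is exponentially small in $N$. We obtain it by combining scalar and mixed norm level sets, which resemble those of Muscalu and Oliveira, with an entropy bound.
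\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a real function $P$ on $\R^n$ and $f\in L^2(\R^n)$, let
\[
e^{itP(D)}f(x)=(2\pi)^{-n}\int e^{i(x\cdot\xi+tP(\xi))}\widehat f(\xi)\,d\xi .
\]
\emph{Carleson's problem} is to find the exponents $s$ for which
\begin{equation}\label{conv}
\lim_{t\to0}e^{itP(D)}f(x)=f(x)\quad\text{for almost every }x,\text{ whenever }f\in H^s(\R^n).
\end{equation}
The problem is closely tied to Fourier extension theory, since it concerns the size of an extension operator on an arbitrary graph $t=t(x)$. Our main interest is in the \emph{nonelliptic Schr\"odinger equation}, whose symbol is
\begin{equation}\label{saddle}
P(\xi)=\xi_1^2-\xi_2^2\pm\xi_3^2\pm\dots\pm\xi_n^2,\qquad n\ge2 .
\end{equation}
For these symbols Rogers, Vargas and Vega \cite{RVV} showed that \eqref{conv} is true for $s>\frac12$ and false for $s<\frac12$. They also proved it for $s=\frac12$ when $n=2$. The following case remained.

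\begin{question}\label{question}
Does \eqref{conv} hold for the symbols \eqref{saddle} when $s=\frac12$ and $n\ge3$?
\end{question}

\begin{remark}
For $P(\xi)=|\xi|^2$ the threshold is lower. It is $\frac14$ when $n=1$, by Carleson \cite{Car} and Dahlberg and Kenig \cite{DK}. Sj\"olin \cite{Sj} and Vega \cite{Ve} proved \eqref{conv} for $s>\frac12$ in every dimension. The threshold $\frac{n}{2(n+1)}$ was identified by Bourgain \cite{Bo}, Du, Guth and Li \cite{DGL}, and Du and Zhang \cite{DZ}, and convergence at that exponent is the subject of the recent preprints \cite{OA}. None of these results is used here.
\end{remark}

\begin{remark}
The condition $s>\frac12$ is sufficient for very general symbols, by Ben-Artzi and Devinatz \cite{BD} and \cite{RVV}. We refer to Chu \cite{Chu} for a recent account and for counterexamples for generalizations of \eqref{saddle}. The usual proof gives the exponent $\frac12$ for each dyadic piece of $f$, and so covers the Besov space $B^{1/2}_{2,1}$. The difficulty at the endpoint is to add pieces whose norms are only square summable.
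\end{remark}

We answer Question \ref{question} for a large class of equations. Say that a real continuous function $P$ is \emph{of principal type and order $a$} if, for large $|\xi|$, it is smooth and
\begin{equation}\label{principal}
|\nabla P(\xi)|\ge c|\xi|^{a-1},\qquad |\partial^\kappa P(\xi)|\le C_\kappa|\xi|^{a-|\kappa|}\quad\text{for all }\kappa,
\end{equation}
with $c>0$. Write $f=\sum_{k\ge0}f_k$, where $\widehat{f_0}$ is the restriction of $\widehat f$ to $|\xi|<2$ and $\widehat{f_k}$, $k\ge1$, is its restriction to $2^k\le|\xi|<2^{k+1}$. The functions
\[
U_k(x,t):=e^{itP(D)}f_k(x)
\]
are bounded and continuous. For each $t$ their sum converges in $L^2$ to $e^{itP(D)}f$, and we use this sum to define the solution pointwise.

\begin{theorem}\label{main}
Let $P$ be of principal type and order $a>1$, and let $f\in H^{1/2}(\R^n)$. For almost every $x$, the series $\sum_k|U_k(x,t)|$ converges uniformly in $t\in\R$. Hence $t\mapsto e^{itP(D)}f(x)$ is continuous for almost every $x$, and \eqref{conv} holds with $s=\frac12$.

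In particular, for the symbols \eqref{saddle} and every $n\ge2$, \eqref{conv} holds if and only if $s\ge\frac12$.
\end{theorem}

The ``only if'' part is the result of \cite{RVV} quoted above. The positive part follows from a maximal inequality that is valid for fractal measures as well. Call a Borel measure $\nu$ on $\R^n$ \emph{$\alpha$-admissible} if it is supported in a ball of radius one and $\nu(B(x,r))\le r^\alpha$ for all $x$ and $r$.

\begin{theorem}\label{maximal}
Let $P$ be as in Theorem \ref{main}, $0<\alpha\le n$, $s=\frac{n+1-\alpha}2$ and $f\in H^s(\R^n)$. For every $\alpha$-admissible $\nu$ and every $\eta>0$,
\[
\nu\Big\{x:\ \sup_{t\in\R}\sum_k|U_k(x,t)|>\eta\Big\}\lesssim\eta^{-2}\|f\|_{H^s}^2 .
\]
Moreover, the series converges uniformly in $t$ for $\mathcal H^\alpha$-almost every $x$.
\end{theorem}

\begin{remark}
For homogeneous symbols and $s>\frac{n+1-\alpha}2$, convergence $\mathcal H^\alpha$-almost everywhere was proved by Eceizabarrena and Ponce-Vanegas \cite{EP}. They also showed that this exponent cannot be lowered for certain saddles and certain $\alpha$. Theorem \ref{maximal} supplies the endpoint.
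\end{remark}

The dyadic pieces can be added because few of them are large at the same time.

\begin{theorem}\label{count}
Under the hypotheses of Theorem \ref{maximal}, there is $\varepsilon=\varepsilon(n,a)>0$ such that for all $N\ge1$ and $\eta>0$,
\[
\nu\big\{x:\ \text{for some $t$, }\ |U_k(x,t)|>\eta\text{ for at least $N$ values of }k\big\}\lesssim2^{-\varepsilon N}\eta^{-2}\|f\|_{H^s}^2 .
\]
\end{theorem}

\begin{remark}
Theorem \ref{count} does not come from a bilinear gain: two pieces with widely separated frequencies can be large together on a set of measure about one. Also, Theorem \ref{main} is false for $a=1$. Both examples are in Appendix \ref{examples}.
\end{remark}

Our argument has features in common with the approach of Muscalu and Oliveira \cite{MO} to the extension problem. They reduce an extension operator to its values on the cells of a space-time grid, and count the cells in a level set one slice at a time, comparing the scalar size on a cell with a mixed $L^2$ norm on the slice. Transversality is applied only to a lower-dimensional problem, while Bessel's inequality takes care of the other variables. We make a similar comparison at all frequencies at once.

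In \cite{MO} the scalar and mixed norm quantities are linked by the hypothesis that one input is a tensor. We make no such hypothesis, and use a different product structure: the energy of the solution is close to a tensor as a function of \emph{position and direction}. The errors in this approximation are summable over all scales, which is what the endpoint requires.

Several ideas are borrowed. The division into broad and narrow cases is that of Bourgain and Guth \cite{BG}. Transversality enters through an inequality of Serre \cite{Se}, a relative of Guth's endpoint multilinear Kakeya theorem \cite{Gu}, and the step that precedes it is in the spirit of Allard's constancy lemma \cite{Al}. Telescoping entropy along a tree (see for instance \cite{HS}) and translating a grid at random \cite{NTV} are standard devices.

Section \ref{model} sets up the discrete model, and Section \ref{broad} introduces broad cells and the tensor defect. The four building blocks are stated in Section \ref{blocks} and proved in Sections \ref{pfbessel}, \ref{pftransport} and \ref{pftransv}. Section \ref{level} combines them into a level set estimate, from which the theorems are deduced in Section \ref{pfthms}. Section \ref{remarks} has some final comments. Appendix \ref{examples} contains the examples, and Appendix \ref{technical} states the results that we quote.

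\section{The discrete model}\label{model}

Fix $P$, $\alpha$, $s$ and $f$ as in Theorem \ref{maximal}, and put $b=\min\{1,a-1\}$. Implicit constants depend only on $n$, $\alpha$ and $P$. Let $k_*$ and $g_*$ be large integers depending only on $n$ and $P$. The model has two integer parameters $k_0\ge k_*$ and $g\ge g_*$, and we write $\sigma=2^{-g}$. Throughout, $\mu$ is a Borel measure on $\R^{n+1}$ such that
\begin{equation}\label{graph}
\mu(B(x,r)\times\R)\le r^\alpha\qquad\text{for all }x\in\R^n,\ r>0 .
\end{equation}

\subsection{Cells}
For $j\ge0$ let
\[
\lambda_j=2^{k_0+jg},\qquad \ell_j=\lambda_j^{-1},\qquad h_j=2^{-\lfloor a(k_0+jg)\rfloor}\approx\lambda_j^{-a}.
\]
Then $\ell_{j+1}=\sigma\ell_j$ and $h_{j+1}\le\sigma h_j$. Fix $z_0\in\R^{n+1}$, and let $\mathcal D_j$ be the lattice tiling of $\R^{n+1}$ generated by $z_0+[0,\ell_j)^n\times[0,h_j)$. Its elements are the \emph{cells of generation $j$}, and $\gen Q$ denotes the generation of $Q$. The tilings are nested. The weight adapted to generation $j$ is
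\[
w_j(x,t)=\ell_j^{-n}h_j^{-1}(1+|x|/\ell_j)^{-n-1}(1+|t|/h_j)^{-2}.
\]
For $j\ge1$, a point is \emph{$j$-central} if it lies in the concentric dilate, by the factor $1-\frac1{2(n+1)^2}$, of the cell of generation $j-1$ that contains it.

\subsection{Waves and their energy}
Waves are attached to odd generations only. For odd $j$ put $u_j=U_{k_0+jg}$. Split frequency space into a lattice of cubes $\tau$ of side $\lambda_{j-1}=\sigma\lambda_j$ and center $\xi_\tau$. Then $u_j=\sum_\tau u_\tau$, where $\tau$ runs over the cubes that meet the annulus $\lambda_j\le|\xi|<2\lambda_j$ and the cutoffs are sharp.

Let $\Omega$ be a maximal $\sigma$-separated subset of the unit sphere, so that $\log\#\Omega\lesssim g$. To each $\tau$ assign a direction $\omega(\tau)\in\Omega$ within distance $\sigma$ of $\nabla P(\xi_\tau)/|\nabla P(\xi_\tau)|$.

\begin{definition}
For odd $j$, $\omega\in\Omega$, $\Gamma\subset\Omega$ and a cell $R$, set
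\[
u_{j,\Gamma}=\sum_{\omega(\tau)\in\Gamma}u_\tau,\qquad
\rho_{j,\omega}=\lambda_j^{n+a-\alpha}\sum_{\omega(\tau)=\omega}|u_\tau|^2*w_{j-1},\qquad
m_\omega(R)=\int_R\rho_\omega^{>\gen R},
\]
where $\rho_\omega^{>i}$ is the sum of the $\rho_{j,\omega}$ over odd $j>i$. A subscript $\Gamma$ on $\rho$ or $m$ denotes the sum over $\omega\in\Gamma$.
\end{definition}

Thus $m_\Gamma(R)$ is the energy in $R$ of the waves that are finer than $R$ and have directions in $\Gamma$. It is finite by Proposition \ref{scalar} below. For any family of disjoint cells $Q\subset R$,
\begin{equation}\label{superadd}
\sum_Qm_\omega(Q)\le m_\omega(R).
\end{equation}

\section{Broad cells versus narrow cells}\label{broad}

Fix $\Gamma\subset\Omega$. The distribution of directions in a cell $Q$ is $p_\omega(Q)=m_\omega(Q)/m_\Gamma(Q)$, $\omega\in\Gamma$. We set $p_\omega(Q)=0$ if $m_\Gamma(Q)=0$.

\begin{definition}
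Let $V\ne\{0\}$ be a subspace of $\R^n$ and $0<\gamma<1$. A cell $Q$ is \emph{narrow} if there is a unit vector $e\in V$ such that
\begin{equation}\label{narrow}
\sum_{\omega\in\Gamma}m_\omega(Q)(\omega\cdot e)^2\le\gamma\,m_\Gamma(Q).
\end{equation}
Otherwise $Q$ is \emph{broad}.
\end{definition}

In a narrow cell we will lower the dimension of $V$. In a broad cell we need to know how the distribution of directions depends on position.

\begin{definition}
Let $q'$ be a cell of even generation at least $2$, and let $Q$ be its grandparent. The \emph{tensor defect} of $q'$ is
\[
\Delta(q')=\sum_{\omega\in\Gamma}\Big(\sqrt{m_\omega(q')}-\sqrt{p_\omega(Q)\,m_\Gamma(q')}\Big)^2\le2m_\Gamma(q').
\]
\end{definition}

If all the grandchildren of $Q$ have zero defect, then $m_\omega(q')$ is a function of $\omega$ times a function of $q'$. The next claim bounds the total defect independently of the number of generations.

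\begin{claim}\label{entropy}
For every cell $R$, the sum of $\Delta(q')$ over all $q'$ of even generation whose grandparent is contained in $R$ is $O(g\,m_\Gamma(R))$.
\end{claim}

\begin{proof}
Let $H(Q)=\sum_{\omega\in\Gamma}m_\omega(Q)\log(1/p_\omega(Q))$, where terms with zero mass are omitted. Then $0\le H(Q)\le m_\Gamma(Q)\log\#\Omega$.

Let $q'$ be a grandchild of a cell $Q$ of even generation, and put $x_\omega=m_\omega(q')$ and $y_\omega=p_\omega(Q)m_\Gamma(q')$. We have $\sum x_\omega=\sum y_\omega$ and $x\log(x/y)\ge2x-2\sqrt{xy}$. Therefore
\[
\sum_\omega m_\omega(q')\log\frac1{p_\omega(Q)}=H(q')+\sum_\omega x_\omega\log\frac{x_\omega}{y_\omega}\ge H(q')+\Delta(q').
\]
Summing over the grandchildren and using \eqref{superadd} gives $\sum_{q'}\Delta(q')\le H(Q)-\sum_{q'}H(q')$. These inequalities telescope. The total is at most the sum of $H(Q)$ over the maximal cells of even generation in $R$, which is at most $m_\Gamma(R)\log\#\Omega$.
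\end{proof}

\section{The method and its building blocks}\label{blocks}

The proof rests on Claim \ref{entropy} and on the following four estimates.

\medskip\noindent(1) \underline{The scalar bound.} This is the classical estimate for one frequency, localized to a cell.

\begin{proposition}\label{scalar}
For every cell $R$ and every $\Gamma\subset\Omega$,
\begin{equation}\label{bessel}
\sum_{\substack{j>\gen R\\ j\text{ odd}}}\ \sum_{\substack{q\in\mathcal D_j\\ q\subset R}}\ell_j^\alpha\sup_q|u_{j,\Gamma}|^2\lesssim m_\Gamma(R).
\end{equation}
Moreover, for every ball $B\subset\R^n$ of radius one,
\begin{equation}\label{total}
\sum_{R\in\mathcal D_0,\ R\cap(B\times\R)\ne\emptyset}m_\Omega(R)\lesssim\|f\|_{H^s}^2 .
\end{equation}
\end{proposition}

By \eqref{graph}, $\mu(q)\lesssim\ell_j^\alpha$ for $q\in\mathcal D_j$. Hence \eqref{bessel} gives:

\begin{corollary}\label{cheb}
$\mu\{z\in R:\ |u_{j,\Gamma}(z)|>\eta\text{ for some odd }j>\gen R\}\lesssim\eta^{-2}m_\Gamma(R)$.
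\end{corollary}

\medskip\noindent(2) \underline{The mixed norm bound.} Let $V$ be a subspace of dimension $d\ge1$, and let $L\ge1$. Tile $\R^n$ by a lattice of boxes $Y$ with $d$ sides of length $L\ell_j$ parallel to $V$ and $n-d$ sides of length $\ell_j$ parallel to $V^\perp$. A \emph{slab of generation $j$} is a set $S=Y\times I$, where $I$ is the time interval of a cell of $\mathcal D_j$. A cell of generation $j$ \emph{belongs} to the slab of generation $j$ that contains its center. A wave that travels along $V$ cannot concentrate on a few slabs over each $Y$:

\begin{proposition}\label{mixed}
Suppose that $\sigma\le1/L$ and that $\dist(\omega,V)\le1/L$ for all $\omega\in\Gamma$. Let $j$ be odd, $Q\in\mathcal D_{j-1}$, and let $\mathbb Y$ be a set of children of $Q$. Assume that, for each $Y$, at most $T$ of the slabs $Y\times I$ have a cell of $\mathbb Y$ belonging to them. Then
\[
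\sum_{q\in\mathbb Y}\ell_j^\alpha\sup_q|u_{j,\Gamma}|^2\lesssim TL^{-1/2}\int_Q\rho_{j,\Gamma}.
\]
\end{proposition}

\medskip\noindent(3) \underline{Transport of energy.} Seen from a coarser generation, $\rho_{j,\omega}$ is almost invariant under spatial translations in the direction $\omega$.

\begin{proposition}\label{transport}
For odd $j$, $\omega\in\Omega$ and $\Phi\in C_c^\infty(\R^{n+1})$,
\[
\Big|\int(\omega\cdot\nabla_x\Phi)\,\rho_{j,\omega}\Big|\lesssim\int\big(\sigma|\nabla_x\Phi|+\lambda_j^{1-a}|\partial_t\Phi|\big)\rho_{j,\omega}.
\]
\end{proposition}

\medskip\noindent(4) \underline{Transversality for almost tensors.} This is an estimate of Kakeya type in which the total mass is replaced by a defect. Here $B_r$ is the ball of radius $r$ about the origin of $\R^d$.

\begin{proposition}\label{transv}
Let $1\le d\le n$, $0<\gamma<1$ and $K=6n^2(2/\gamma)^n$. For $\omega$ in a finite set, let $v_\omega\in\R^d$ and $p_\omega\ge0$ satisfy $|v_\omega|\le1$, $\sum p_\omega=1$, and $\sum p_\omega(v_\omega\cdot e)^2\ge\gamma$ for all unit vectors $e$. Let $G_\omega$ and $F$ be nonnegative Lipschitz functions on $B_K$ with $\int_{B_K}F\le\gamma^2/4$. Put
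\[
D=\sum_\omega D_\omega,\qquad D_\omega=\int_{B_K}\Big(\big(\sqrt{G_\omega}-\sqrt{p_\omega F}\big)^2+|v_\omega\cdot\nabla G_\omega|\Big),
\]
\[
Z=\Big\{y\in B_n:\ \sum_\omega G_\omega(y)(v_\omega\cdot e)^2\ge\gamma^2\text{ for all unit vectors }e\Big\}.
\]
Then $|Z|\lesssim K^2\gamma^{-6}D^{1+1/n}$.
\end{proposition}

\section{Proof of Propositions \ref{scalar} and \ref{mixed} -- scalar and mixed norm bounds}\label{pfbessel}

Fix a Schwartz function $\psi$ on $\R^{n+1}$ with $|\psi|\ge1$ on $[-n,n]^{n+1}$ and with $\widehat\psi$ supported in the unit ball. For a box $X$, let $\psi_X$ be the composition of $\psi$ with an affine map of $X$ onto the cube of side one centered at the origin.

Let $j$ be odd and $Q\in\mathcal D_{j-1}$, and put $v=\psi_Qu_{j,\Gamma}$. The functions $\psi_Qu_\tau$ have boundedly overlapping Fourier supports, and $|\psi_Q|^2\lesssim\mathbf 1_Q*w_{j-1}$. Hence
\begin{equation}\label{orth}
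\lambda_j^{n+a-\alpha}\|v\|_{L^2(\R^{n+1})}^2\lesssim\lambda_j^{n+a-\alpha}\sum_{\omega(\tau)\in\Gamma}\|\psi_Qu_\tau\|_2^2\lesssim\int_Q\rho_{j,\Gamma}.
\end{equation}
If a function $W$ has spatial frequencies $O(\lambda_j)$ and temporal frequencies $O(\lambda_j^a)$, then a reproducing formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{locconst}
\sup_q|W|^2\lesssim\lambda_j^{n+a}\int_q|W|^2*w_j,\qquad q\in\mathcal D_j .
\end{equation}

\begin{proof}[Proof of Proposition \ref{scalar}]
Apply \eqref{locconst} to $v$, sum over the children of $Q$, and use \eqref{orth}. Summing the result over $Q\subset R$ and over $j$ gives \eqref{bessel}.

For \eqref{total} we use the standard proof of local smoothing (see \cite{KPV}). Since $\sigma$ is small, for each $\tau$ there is an index $i$ such that $|\partial_iP|\gtrsim\lambda_j^{a-1}$ on $\tau$. We may then replace the variable $\xi_i$ by $P(\xi)$ on $\tau$. Plancherel's theorem in $t$ and in the variables $x'=(x_l)_{l\ne i}$ gives
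\[
\sup_{x_i}\iint|u_\tau|^2\,dx'\,dt\lesssim\lambda_j^{1-a}\|u_\tau(\cdot,0)\|_2^2 .
\]
The same bound holds for $|u_\tau|^2*w_{j-1}$. The cells in \eqref{total} lie over a ball of radius $O(1)$, so the sum is at most a constant times $\sum_j\lambda_j^{n+1-\alpha}\|u_j(\cdot,0)\|_2^2\lesssim\|f\|_{H^s}^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mixed}]
Write $\lambda=\lambda_j$. Tile $\R$ by intervals $J$ of length $Lh_j$, and let $W=W_{Y,J}=\psi_{Y\times J}\,v$. We first show that
\begin{equation}\label{bernstein}
\sup_t\|W(\cdot,t)\|_{L^2(\R^n)}^2\lesssim L^{-1/2}\lambda^a\|W\|_{L^2(\R^{n+1})}^2 .
\end{equation}
Let $\widetilde P$ be a function on $\R^n$ that equals $\lambda^{-a}P(\lambda\xi)$ near $1\le|\xi|\le2$, with derivatives of each order bounded uniformly in $\lambda$. The space-time Fourier support of $u_{j,\Gamma}$ consists of points $(\lambda\xi,\lambda^a\widetilde P(\xi))$ with $|\xi|\le2$ and $|\pi_{V^\perp}\nabla\widetilde P(\xi)|\lesssim1/L$, where $\pi$ denotes orthogonal projection. If $(\lambda\zeta,\lambda^a\zeta_0)$ is in the Fourier support of $W$, there is such a $\xi$ with
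\[
|\pi_V(\zeta-\xi)|+|\zeta_0-\widetilde P(\xi)|\lesssim1/L .
\]
Consider the function $\varphi(\xi')=\widetilde P(\pi_V\zeta+\xi')$ on $V^\perp$. At the point $\xi'=\pi_{V^\perp}\xi$ we have $|\nabla\varphi(\xi')|\lesssim1/L$ and $|\zeta_0-\varphi(\xi')|\lesssim1/L$. By Theorem \ref{yomdin} with $k=2n$, for fixed $\zeta$ the possible values of $\zeta_0$ are covered by $O(L^{1/2})$ intervals of length $1/L$. (If $V=\R^n$, then $O(1)$ intervals suffice.) Now \eqref{bernstein} follows from the Cauchy--Schwarz inequality in the temporal frequency and Plancherel's theorem.

Suppose that the center of $I$ is in $J$. Then $|u_{j,\Gamma}|\le|W|$ on each child of $Q$ that belongs to $Y\times I$. By \eqref{locconst} and \eqref{bernstein}, the sum of $\ell_j^\alpha\sup_q|u_{j,\Gamma}|^2$ over these children is at most a constant times
\[
\lambda^{n+a-\alpha}\int_{\R^n\times I}|W|^2*w_j\lesssim\lambda^{n-\alpha}\sup_t\|W(\cdot,t)\|_2^2\lesssim L^{-1/2}\lambda^{n+a-\alpha}\|W_{Y,J}\|_2^2 .
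\]
For each pair $(Y,J)$ at most $T$ intervals $I$ occur. Since $\sum_{Y,J}|\psi_{Y\times J}|^2\lesssim1$, the proposition follows from \eqref{orth}.
\end{proof}

\section{Proof of Proposition \ref{transport} -- transport of energy}\label{pftransport}

Fix $\tau$ with $\omega(\tau)=\omega$, and let $c_\tau=|\nabla P(\xi_\tau)|^{-1}\lesssim\lambda_j^{1-a}$. For $\xi,\xi'\in2\tau$ put
\[
\beta(\xi,\xi')=\omega-c_\tau\int_0^1\nabla P\big(\xi'+r(\xi-\xi')\big)\,dr .
\]
Then $\omega\cdot(\xi-\xi')-c_\tau(P(\xi)-P(\xi'))=(\xi-\xi')\cdot\beta(\xi,\xi')$. Writing $|u_\tau|^2$ as a double integral in $\xi$ and $\xi'$, we obtain
\begin{equation}\label{continuity}
\omega\cdot\nabla_x|u_\tau|^2=c_\tau\,\partial_t|u_\tau|^2+\operatorname{div}_x\mathcal J_\tau,
\end{equation}
where $\mathcal J_\tau$ is the same double integral with the factor $\beta$ inserted.

By \eqref{principal}, $|\partial^\kappa\beta|\lesssim\sigma(\sigma\lambda_j)^{-|\kappa|}$ for every $\kappa$, including $\kappa=0$. Multiply $\beta$ by a bump function that equals one on $\tau\times\tau$ and is supported in $2\tau\times2\tau$. The kernel of the resulting bilinear multiplier is $O(\sigma\varpi(y)\varpi(y'))$, where $\varpi(y)=\ell_{j-1}^{-n}(1+|y|/\ell_{j-1})^{-n-1}$. Thus
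\[
|\mathcal J_\tau|\lesssim\sigma(|u_\tau|*_x\varpi)^2\lesssim\sigma\,|u_\tau|^2*_x\varpi .
\]
Since $\varpi*\varpi\lesssim\varpi$, it follows that $|\mathcal J_\tau*w_{j-1}|\lesssim\sigma\,|u_\tau|^2*w_{j-1}$. To finish, convolve \eqref{continuity} with $w_{j-1}$, integrate by parts against $\Phi$, and sum in $\tau$. \qed

\section{Proof of Proposition \ref{transv} -- transversality for almost tensors}\label{pftransv}

We first show that $F$ is almost constant. Let $A$ be the mean of $\sqrt F$ on $B_{2n}$. Since $|B_{2n}|\ge1$, we have $A^2\le\gamma^2/4$.

\begin{claim}\label{constancy}
$\int_{B_{2n}}(\sqrt F-A)^2\lesssim K\gamma^{-1}D$.
\end{claim}

\begin{proof}
Call $\omega$ \emph{good} if $p_\omega>0$ and $D_\omega\le2\gamma^{-1}p_\omega D$. The sum of $p_\omega$ over the other indices is at most $\gamma/2$. So for each unit vector $e$ there is a good $\omega$ with $(v_\omega\cdot e)^2\ge\gamma/2$. Taking $e$ orthogonal to the vectors already chosen, we find vectors $v_1,\dots,v_d$ with good indices and with $|\det(v_1,\dots,v_d)|\ge(\gamma/2)^{d/2}$.

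Let $\omega$ be good, and let $B'$ be a ball such that $B'$ and $B'+rv_\omega$ lie in $B_K$, where $|r|\le K$. Since $(\sqrt x-\sqrt y)^2\le|x-y|$,
\[
\int_{B'}\big(\sqrt{G_\omega}(y+rv_\omega)-\sqrt{G_\omega}(y)\big)^2dy\le|r|\int_{B_K}|v_\omega\cdot\nabla G_\omega|\le KD_\omega .
\]
Replace $G_\omega$ by $p_\omega F$ using the triangle inequality, and divide by $p_\omega$. This gives
\begin{equation}\label{shift}
\int_{B'}\big(\sqrt F(y+rv_\omega)-\sqrt F(y)\big)^2dy\lesssim K\gamma^{-1}D .
\end{equation}
By Cramer's rule, each $y'\in B_{4n}$ has the form $\sum r_iv_i$ with $|r_i|\le4n(2/\gamma)^{d/2}$. By the choice of $K$, the translates of $B_{2n}$ by the partial sums all lie in $B_K$. Applying \eqref{shift} $d$ times,
\[
\int_{B_{2n}}\big(\sqrt F(y+y')-\sqrt F(y)\big)^2dy\lesssim K\gamma^{-1}D .
\]
The claim follows by integrating over $y'\in B_{4n}$ and using Jensen's inequality.
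\end{proof}

We now subtract the constant background. Put $H_\omega=(G_\omega-2p_\omega A^2)_+$. Then $H_\omega\le2(\sqrt{G_\omega}-\sqrt{p_\omega}A)^2$, so Claim \ref{constancy} gives
\[
\sum_\omega\int_{B_{2n}}H_\omega\lesssim D+\int_{B_{2n}}(\sqrt F-A)^2\lesssim K\gamma^{-1}D .
\]
Also $|v_\omega\cdot\nabla H_\omega|\le|v_\omega\cdot\nabla G_\omega|$ almost everywhere. Let $\chi\ge0$ be a smooth function that equals one on $B_n$ and is supported in $B_{2n}$, and define
\[
\mathcal T=\chi\sum_\omega H_\omega\,v_\omega\otimes v_\omega .
\]
This is a compactly supported Lipschitz field of positive semidefinite matrices, and
\[
\|\operatorname{Div}\mathcal T\|_1\le\sum_\omega\|v_\omega\cdot\nabla(\chi H_\omega)\|_1\lesssim K\gamma^{-1}D .
\]
On $Z$, all eigenvalues of $\mathcal T$ are at least $\gamma^2-2A^2\ge\gamma^2/2$.

We may assume that $|Z|>0$. If $d\ge2$, Theorem \ref{serre} gives $|Z|^{1-1/d}\lesssim K\gamma^{-3}D$. If $d=1$, the same inequality follows from $\|\mathcal T\|_\infty\le\|\mathcal T'\|_1$. Since $|Z|\lesssim1$ and $1-\frac1d\le\frac n{n+1}$, we conclude that $|Z|\lesssim(K\gamma^{-3}D)^{1+1/n}$. \qed

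\section{The level set estimate}\label{level}

For a cell $R$, a set $\Gamma\subset\Omega$ and $\eta>0$, let $\mathbb E_d(R,\Gamma,\eta)$ be the set of $z\in R$ for which there are at least $d+1$ odd integers $j>\gen R$ such that
\begin{equation}\label{large}
z\text{ is $j$-central}\qquad\text{and}\qquad|u_{j,\Gamma}(z)|>\eta .
\end{equation}

\begin{proposition}\label{key}
For each $0\le d\le n$ there is $\varepsilon_d>0$, depending only on $d$ and $n$, with the following property. Let $\sigma^b\le\theta\le\frac12$, let $V$ be a subspace of dimension $d$, and suppose that $\dist(\omega,V)\le\theta$ for all $\omega\in\Gamma$. Then, for every cell $R$ and every $\eta>0$,
\[
\mu\big(\mathbb E_d(R,\Gamma,\eta)\big)\lesssim g\,\theta^{\varepsilon_d}\eta^{-2}m_\Gamma(R).
\]
\end{proposition}

\subsection{The mechanism in the case $n=d=1$}
This subsection is informal and is not used in the proof. Suppose that a slow wave and a much faster wave are both large at most points of a graph $t=t(x)$. On the time scale of the slow wave, the fast one crosses an interval $Y$ instantly. Unless most of its energy is wasted, the graph must then be almost horizontal over a good part of $Y$. A graph can do this at only a few heights over the same $Y$. But the slow wave keeps its mass in $Y$ for a long time, so these few heights see only a small part of its energy.

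For $d\ge2$ we need the fast waves to fill a $d$-dimensional slab, although each of them only moves along a line. This can fail because their directions do not span $V$, and then we use induction. It can also fail because they cross in a sparse set of cells, and then we use Proposition \ref{transv}. The same fast waves may cross at very many scales, which is why the crossings have to be charged to the tensor defect and not to the energy.

\subsection{Proof of Proposition \ref{key}}
We use induction on $d$. If $d=0$, then $\Gamma$ is empty and there is nothing to prove. Let $d\ge1$. By homogeneity we take $\eta=1$, and we write $\mathbb E=\mathbb E_d(R,\Gamma,1)$. Set
\[
L=\theta^{-\frac1{n+2}},\qquad\gamma=L^{-\frac1{16n(n^2+2n+6)}},\qquad K=6n^2(2/\gamma)^n .
\]
By Corollary \ref{cheb}, we may assume that $L$ is larger than any fixed constant. We record that
\begin{equation}\label{param}
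\max\{\sigma,\sigma^{a-1}\}\le\theta=L^{-n-2},\qquad K^{n+2}\gamma^{-6}\lesssim L^{\frac1{16n}} .
\end{equation}
Broad cells, narrow cells and slabs refer to these $\Gamma$, $V$, $\gamma$ and $L$. For $z\in\mathbb E$, let $j(z)$ be the least odd $j>\gen R$ that satisfies \eqref{large}, and let $q(z)$ be the cell of generation $j(z)$ that contains $z$.

\medskip\noindent\underline{Narrow cells.}
Let $Q$ be maximal among the narrow cells contained in $R$, and let $e$ be as in \eqref{narrow}. Put $\Gamma_Q=\{\omega\in\Gamma:|\omega\cdot e|\le\gamma^{1/4}\}$. Then
\[
m_{\Gamma\setminus\Gamma_Q}(Q)\le\gamma^{1/2}m_\Gamma(Q).
\]
The elements of $\Gamma_Q$ are within $\theta'=2\gamma^{1/4}$ of the $(d-1)$-dimensional space $V\cap e^\perp$, and $\sigma^b\le\theta'\le\frac12$.

If $z\in\mathbb E$ and $q(z)\subset Q$, then \eqref{large} holds for at least $d$ odd integers $j>j(z)\ge\gen Q$. So either $z\in\mathbb E_{d-1}(Q,\Gamma_Q,\frac12)$, or $|u_{j,\Gamma\setminus\Gamma_Q}(z)|>\frac12$ for some odd $j>\gen Q$. Apply the induction hypothesis in the first case and Corollary \ref{cheb} in the second, and sum in $Q$ using \eqref{superadd}:
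\begin{equation}\label{part1}
\mu\{z\in\mathbb E:\ q(z)\text{ lies in a narrow cell contained in }R\}\lesssim\big(g\gamma^{\varepsilon_{d-1}/4}+\gamma^{1/2}\big)m_\Gamma(R).
\end{equation}
For all other $z\in\mathbb E$, both $q(z)$ and its parent are broad.

\medskip\noindent\underline{The scalar level set.}
Since $d\ge1$, each $z\in\mathbb E$ satisfies \eqref{large} for some odd $j>j(z)$. By Corollary \ref{cheb}, $\mu\{z\in\mathbb E:q(z)=q\}\lesssim m_\Gamma(q)$ for each cell $q$. By \eqref{bessel}, the sum of $\ell_{\gen q}^\alpha$ over the distinct cells of the form $q=q(z)$ is $O(m_\Gamma(R))$. Therefore
\begin{equation}\label{part2}
\mu\{z\in\mathbb E:\ m_\Gamma(q(z))\le\gamma\ell_{j(z)}^\alpha\}\lesssim\gamma\,m_\Gamma(R).
\end{equation}
Let $\mathbb X$ be the set of cells $q(z)$, where $z\in\mathbb E$ is not counted in \eqref{part1} or \eqref{part2}. A cell $q\in\mathbb X$ of generation $j$ has a broad parent, contains a $j$-central point, and satisfies
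\begin{equation}\label{rich}
\sup_q|u_{j,\Gamma}|>1,\qquad\sum_{\omega\in\Gamma}m_\omega(q)(\omega\cdot e)^2\ge\gamma^2\ell_j^\alpha\quad\text{for all unit vectors }e\in V .
\end{equation}
It remains to estimate the $\mu$-measure of the union of the cells in $\mathbb X$.

\medskip\noindent\underline{The mixed norm level sets.}
For a slab $S$ of odd generation $j$ with center $(x_S,t_S)$, let $\mathbb X_S$ be the set of cells of $\mathbb X\cap\mathcal D_j$ that belong to $S$. We only consider slabs with $\mathbb X_S\ne\emptyset$. Define
\[
S^*=\big\{|\pi_V(x-x_S)|\le2KL\ell_j,\ \ |\pi_{V^\perp}(x-x_S)|\le(2n+4)\ell_j,\ \ |t-t_S|\le(2n+4)h_j\big\},
\]
and let $3S^*$ be its concentric triple. The set $S^*$ contains the cells of $\mathbb X_S$, and so it contains a $j$-central point. By \eqref{param}, $KL\sigma\lesssim1/L$. Hence $S^*$ is contained in a single cell $Q_S\subset R$ of generation $j-1$. This cell is the parent of every cell of $\mathbb X_S$, and it is broad.

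We classify the slabs by the two quantities
\[
\Theta(S)=\frac{\mu(3S^*)}{L^d\ell_j^\alpha},\qquad M(S)=\frac1{L^d\ell_j^\alpha}\int_{S^*}\rho_\Gamma^{>j}.
\]
Every slab lies in at least one of the sets
\[
\mathbb S_1=\{\Theta\ge L^{-1/4}\},\qquad\mathbb S_2=\{\Theta<L^{-1/4},\ M\ge L^{-1/8}\},\qquad\mathbb S_3=\{M<L^{-1/8}\}.
\]
Let $X_i$ be the union of all cells $q\in\mathbb X_S$ with $S\in\mathbb S_i$, over all generations.

\begin{lemma}\label{three}
The following estimates hold.
\begin{enumerate}
\item[(a)] The orthogonality bound: $\mu(X_1)\lesssim L^{-1/8}m_\Gamma(R)$.
\item[(b)] The covering bound: $\mu(X_2)\le L^{-1/8}m_\Gamma(R)$.
\item[(c)] The transversality bound: $\mu(X_3)\lesssim gL^{-\frac1{16n}}m_\Gamma(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $j$ and a box $Y$. As $I$ varies, the sets $3(Y\times I)^*$ have bounded overlap. They have the same projection to $\R^n$, which is covered by $O((KL)^d)$ balls of radius $\ell_j$. By \eqref{graph}, $\sum_I\Theta(Y\times I)\lesssim K^d$. So only $O(K^dL^{1/4})$ of the slabs $Y\times I$ are in $\mathbb S_1$. Apply Proposition \ref{mixed} in every cell $Q\subset R$ of generation $j-1$, use the first part of \eqref{rich}, and sum in $Q$ and $j$. This gives $\mu(X_1)\lesssim K^dL^{-1/4}m_\Gamma(R)$, and (a) follows from \eqref{param}.

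\smallskip
(b) Select greedily, starting with the coarsest generation, slabs $S_i\in\mathbb S_2$ such that the sets $S_i^*$ are disjoint and every $S^*$ with $S\in\mathbb S_2$ meets some $S_i^*$ of the same or of a coarser generation. Then $S^*\subset3S_i^*$. Hence
\[
\mu(X_2)\le\sum_i\mu(3S_i^*)\le L^{-1/8}\sum_i\int_{S_i^*}\rho_\Gamma^{>\gen R}\le L^{-1/8}m_\Gamma(R).
\]

\smallskip
(c) Fix $S\in\mathbb S_3$ of generation $j$, and write $M=M(S)$. We will apply Proposition \ref{transv} in $V\cong\R^d$, with $v_\omega=\pi_V\omega$ and $p_\omega=p_\omega(Q_S)$ for $\omega\in\Gamma$. The hypothesis on these data holds because $Q_S$ is broad.

Fix a smooth function $0\le\phi\le1$ on $\R^{n+1}$ that equals one on the ball of radius $n+2$ about the origin and is supported in the ball of radius $n+3$. For $y\in B_K\subset V$ put
\[
\Phi_y(x,t)=\phi\Big(\frac{x-x_S}{\ell_j}-Ly,\ \frac{t-t_S}{h_j}\Big).
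\]
Below, $q'$ denotes a cell of generation $j+1$ and $z_{q'}$ is its center. Every $q'$ that meets the support of some $\Phi_y$ is contained in $S^*$, and for each $q'$
\begin{equation}\label{ysupport}
|\{y\in B_K:\ q'\text{ meets the support of }\Phi_y\}|\lesssim L^{-d}.
\end{equation}
Since $j+1$ is even, $m_\omega(q')=\int_{q'}\rho_\omega^{>j}$. Define
\[
G_\omega(y)=\ell_j^{-\alpha}\int\Phi_y\,\rho_\omega^{>j},\qquad
\widetilde G_\omega(y)=\ell_j^{-\alpha}\sum_{q'}\Phi_y(z_{q'})m_\omega(q'),\qquad F=\sum_{\omega\in\Gamma}\widetilde G_\omega .
\]
By \eqref{ysupport}, $\int_{B_K}F\lesssim M<L^{-1/8}$. Hence $\int_{B_K}F\le\gamma^2/4$ for large $L$.

We now estimate $D$, starting with the derivative term. We have
\[
v_\omega\cdot\nabla G_\omega(y)=-L\ell_j^{1-\alpha}\int(v_\omega\cdot\nabla_x\Phi_y)\,\rho_\omega^{>j}.
\]
Replace $v_\omega$ by $\omega$, using $|v_\omega-\omega|\le\theta$, and apply Proposition \ref{transport} to each $\rho_{i,\omega}$ with $i>j$. For these $i$ we have $\ell_j\lambda_i^{1-a}h_j^{-1}\lesssim\sigma^{a-1}\le\theta$; this is where the hypothesis $a>1$ is essential. With \eqref{ysupport} we obtain
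\begin{equation}\label{D1}
\sum_\omega\int_{B_K}|v_\omega\cdot\nabla G_\omega|\lesssim L\theta M\le L^{-n-1}.
\end{equation}
Next, $\Phi_y$ varies by $O(\sigma)$ on each $q'$. So \eqref{ysupport} also gives
\begin{equation}\label{D2}
\sum_\omega\int_{B_K}\Big(\sqrt{G_\omega}-\sqrt{\widetilde G_\omega}\Big)^2\le\sum_\omega\int_{B_K}|G_\omega-\widetilde G_\omega|\lesssim\sigma M\le L^{-n-1}.
\end{equation}
Finally, each $q'\subset S^*$ has grandparent $Q_S$. The triangle inequality in $\ell^2$, with weights $\Phi_y(z_{q'})$, gives
\begin{equation}\label{D3}
\sum_\omega\Big(\sqrt{\widetilde G_\omega(y)}-\sqrt{p_\omega F(y)}\Big)^2\le\ell_j^{-\alpha}\sum_{q'}\Phi_y(z_{q'})\Delta(q').
\end{equation}
Let $\Delta_S=\sum_{q'\subset S^*}\Delta(q')$, and note that $\Delta_S\le2L^d\ell_j^\alpha M$. From \eqref{ysupport}--\eqref{D3},
\begin{equation}\label{D}
D\lesssim L^{-n-1}+\frac{\Delta_S}{L^d\ell_j^\alpha}\lesssim L^{-1/8}.
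\end{equation}

We turn to a lower bound for $|Z|$. Let $q\in\mathbb X_S$ have spatial center $x_q$, and put $y_q=\pi_V(x_q-x_S)/(L\ell_j)$. If $|y-y_q|\le1/L$, then $y\in B_n$ and $\Phi_y=1$ on $q$. Thus $G_\omega(y)\ge\ell_j^{-\alpha}m_\omega(q)$, and $y\in Z$ by \eqref{rich}. These balls of radius $1/L$ have bounded overlap, because the cells belong to one slab. So $|Z|\gtrsim L^{-d}\#\mathbb X_S$. Proposition \ref{transv} and \eqref{D} now yield
\[
L^{-d}\#\mathbb X_S\lesssim K^2\gamma^{-6}L^{-\frac1{8n}}\Big(L^{-n-1}+\frac{\Delta_S}{L^d\ell_j^\alpha}\Big).
\]
The left side is at least $L^{-n}$, since $\mathbb X_S\ne\emptyset$. By \eqref{param}, the first term on the right can be absorbed when $L$ is large. We are left with
\[
\ell_j^\alpha\,\#\mathbb X_S\lesssim K^2\gamma^{-6}L^{-\frac1{8n}}\Delta_S .
\]
Each cell of generation $j+1$ lies in $O(K^d)$ of the sets $S^*$ of generation $j$. Summing over $S\in\mathbb S_3$ and using Claim \ref{entropy},
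\[
\mu(X_3)\lesssim K^{n+2}\gamma^{-6}L^{-\frac1{8n}}\,g\,m_\Gamma(R).
\]
By \eqref{param}, this proves (c).
\end{proof}

Both $\gamma$ and $1/L$ are positive powers of $\theta$, with exponents that depend only on $n$. Adding \eqref{part1}, \eqref{part2} and the three bounds of Lemma \ref{three} closes the induction. \qed

\section{Proofs of Theorems \ref{main}, \ref{maximal} and \ref{count}}\label{pfthms}

\begin{proof}[Proof of Theorem \ref{count}]
Let $O$ be the set of $z\in\R^{n+1}$ such that $|U_k(z)|>\eta$ for at least $N$ values of $k$. This set is open, and we must bound the $\nu$-measure of its projection $O'$ to $\R^n$. For $x\in O'$, let $t(x)$ be the first rational number, in a fixed enumeration, with $(x,t(x))\in O$. Let $\mu$ be the image of $\nu|_{O'}$ under $x\mapsto(x,t(x))$. Then $\mu$ satisfies \eqref{graph} and $\mu(O)=\nu(O')$.

For a given $g$, every $k\ge k_*+g$ has the form $k_0+jg$ with $j\ge1$ odd and $k_*\le k_0<k_*+2g$. Take $g=g_*$ first. Corollary \ref{cheb} and \eqref{total} control these $k$, and the remaining ones satisfy $\|U_k\|_\infty\lesssim\|f\|_2$. Hence $\mu(O)\lesssim\eta^{-2}\|f\|_{H^s}^2$, which proves the theorem for bounded $N$.

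For large $N$ take $g=\lfloor(N-k_*)/(2n+2)\rfloor$. At each point of $O$, more than $2gn$ indices $k\ge k_*+g$ satisfy $|U_k|>\eta$. So $O$ is covered by the $2g$ sets
\[
O_{k_0}=\{z:\ |U_{k_0+jg}(z)|>\eta\text{ for at least $n+1$ odd }j\ge1\}.
\]
Fix $k_0$, and choose the origin $z_0$ of the grid uniformly at random in $[0,\ell_0)^n\times[0,h_0)$. For given $z$ and $j$, the probability that $z$ is not $j$-central is at most $\frac1{2(n+1)}$. So each $z\in O_{k_0}$ satisfies \eqref{large}, with $\Gamma=\Omega$, for $n+1$ odd values of $j$ with probability at least $\frac12$. By Fubini's theorem, there is a grid for which
\[
\mu(O_{k_0})\le2\sum_{R\in\mathcal D_0}\mu\big(\mathbb E_n(R,\Omega,\eta)\big).
\]
Apply Proposition \ref{key} with $V=\R^n$ and $\theta=\sigma^b$ to the cells that meet the support of $\mu$, and use \eqref{total}. Summing in $k_0$,
\[
\mu(O)\lesssim g^2\,2^{-b\varepsilon_ng}\,\eta^{-2}\|f\|_{H^s}^2 .
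\]
Since $g=N/(2n+2)+O(1)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
Apply Theorem \ref{count} for each $N$ at the level $\eta_N=\eta/(2N^2)$. The union of the exceptional sets has $\nu$-measure at most a constant times
\[
\sum_NN^42^{-\varepsilon N}\eta^{-2}\|f\|_{H^s}^2\lesssim\eta^{-2}\|f\|_{H^s}^2 .
\]
Let $x$ be outside this union and let $t\in\R$. Among any finite set of the numbers $|U_k(x,t)|$, the $N$-th largest is at most $\eta_N$. Hence $\sum_k|U_k(x,t)|\le\sum_N\eta_N<\eta$. This proves the maximal inequality.

The functions $\sup_t\sum_{k\ge l}|U_k(x,t)|$ are lower semicontinuous and decrease with $l$. Let $E$ be the Borel set on which their limit is positive. The maximal inequality for $\sum_{k\ge l}f_k$, whose $H^s$ norm tends to zero, shows that $\nu(E)=0$ for every $\alpha$-admissible $\nu$. By Theorem \ref{frostman}, $\mathcal H^\alpha(E)=0$.
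\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\alpha=n$ in Theorem \ref{maximal}. For almost every $x$, the sum $\sum_kU_k(x,\cdot)$ is a uniform limit of continuous functions. At $t=0$ the partial sums converge to $f$ in $L^2$, so the sum equals $f(x)$ for almost every $x$. The symbols \eqref{saddle} satisfy $|\nabla P(\xi)|=2|\xi|$, so they are of principal type and order $2$.
\end{proof}

\section{Further remarks}\label{remarks}

\begin{remark}
Theorem \ref{maximal} implies that $\sup_t|e^{itP(D)}f|$ is locally in $L^r$ for all $r<2$ when $f\in H^{1/2}$. We do not prove the strong bound with $r=2$. In Lemma \ref{three}(b) the same energy may be used at many levels $\eta$, which prevents us from adding the estimates over the levels.
\end{remark}

\begin{remark}
For the symbols \eqref{saddle}, Theorem \ref{yomdin} is not needed. In the proof of Proposition \ref{mixed} one can then take $\varphi$ to be a quadratic polynomial. The part of a ball on which $|\nabla\varphi|\lesssim1/L$ is convex, so $\varphi$ varies by $O(1/L)$ there.
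\end{remark}

\appendix

\section{Examples}\label{examples}

\subsection{Symbols of order one}
The symbol $P(\xi)=\xi_1$ satisfies \eqref{principal} with $a=1$, and its evolution is translation in $x_1$. The space $H^{1/2}(\R)$ contains a nonnegative function that is essentially unbounded near the origin. A sum of its rational translates with summable positive coefficients is essentially unbounded on every interval. Multiplying this sum by a Gaussian in the other variables gives $f\in H^{1/2}(\R^n)$ for which \eqref{conv} fails.

\subsection{Two frequencies can be large together}
Let $n=4$ and $P(\xi)=\xi_1\xi_3+\xi_2\xi_4$. Let $\lambda$ and $\Lambda\ge\lambda^2$ be large powers of two, and let $c=\frac1{10}$. Let $u$ and $v$ be the solutions whose data have as Fourier transforms the $L^1$-normalized indicator functions of
\[
[0,\lambda]\times[0,1]\times[\lambda,\lambda+1]\times[0,1]\qquad\text{and}\qquad[0,\lambda]\times[0,\Lambda]\times[0,1]\times[\Lambda,\Lambda+1].
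\]
The squared $H^{1/2}$ norms of the data are about $1$ and $1/\lambda$. The phase varies by less than one on the respective box in the following ranges, so
\[
\begin{aligned}
|u(x,t)|&\gtrsim1&&\text{if }|x|\le c,\ \ |t|\le c/\lambda,\ \ |x_1+\lambda t|\le c/\lambda,\\
|v(x,t)|&\gtrsim1&&\text{if }|x|\le c,\ \ |x_1|\le c/\lambda,\ \ t=-x_2/\Lambda .
\end{aligned}
\]
Let $\widetilde v(x,t)=\sum_y\pm v(x-ye_1,t+y/\lambda)$, where $y$ runs over $\frac c{2\lambda}\mathbb Z\cap[-\frac c2,\frac c2]$ and the signs are independent and uniform. The expected squared $H^{1/2}$ norm of its datum is about $1$.

For $|x|\le c/2$, choose $y$ nearest to $x_1$ and put $t(x)=-y/\lambda-x_2/\Lambda$. Then $|u(x,t(x))|\gtrsim1$, and $|\widetilde v(x,t(x))|\gtrsim1$ with probability at least $\frac12$. So for some choice of signs both data have norm $O(1)$, and both solutions are large at a common time on a set of $x$ of measure about one. This holds however large $\Lambda$ is.

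\section{Technical results}\label{technical}

\begin{theorem}[Serre \cite{Se}]\label{serre}
Let $d\ge2$, and let $\mathcal T$ be a compactly supported Lipschitz map from $\R^d$ to the symmetric positive semidefinite $d\times d$ matrices. Then
\[
\int_{\R^d}(\det\mathcal T)^{\frac1{d-1}}\le C_d\,\|\operatorname{Div}\mathcal T\|_{L^1}^{\frac d{d-1}},
\]
where the divergence is taken row by row.
\end{theorem}

The next statement is the scalar case of the quantitative Sard theorem.

\begin{theorem}[Yomdin \cite{Yo}]\label{yomdin}
Let $\varphi$ be a real function on the closed ball of radius $2$ in $\R^m$ with $\|\varphi\|_{C^k}\le A$, where $k\ge2$. For $0<\delta\le1$, the set $\varphi(\{|\nabla\varphi|\le A\delta\})$ can be covered by $C(m,k,A)\,\delta^{-m/k}$ intervals of length $\delta$.
\end{theorem}

\begin{theorem}[Frostman; see Chapter 8 of \cite{Ma}]\label{frostman}
If $E\subset\R^n$ is a Borel set with $\mathcal H^\alpha(E)>0$, then $\nu(E)>0$ for some $\alpha$-admissible measure $\nu$.
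\end{theorem}

\end{document}
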